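\documentclass[12pt,leqno]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{rems}[prop]{Remarks}
\newcommand{\step}[2]{\medskip\noindent\textit{Step #1: #2.}}
\newcommand{\thpart}[2]{\smallskip\noindent\textnormal{\textbf{(#1) - #2}}}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\eps}{\varepsilon}
\newcommand{\vph}{\varphi}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\lin}{\mathcal L}
\newcommand{\cA}{\mathcal A}
\newcommand{\cP}{\mathcal P}
\newcommand{\cN}{\mathcal N}
\newcommand{\cM}{\mathcal M}
\newcommand{\bE}{\mathbf E}
\newcommand{\bA}{\mathbf A}
\newcommand{\bW}{\mathbf W}
\newcommand{\mo}{\mathrm m}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\title[Fluid modes without a spectral gap]{Fluid modes without a spectral gap and exponential relaxation of the hydrodynamic fields for the Boltzmann equation}
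\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For soft potentials, the linearized Boltzmann operator has no spectral gap. The spectral picture of Ellis and Pinsky is then lost, and solutions need not converge exponentially. We recover both properties for the hydrodynamic fields, assuming that the initial datum is analytic in the velocity variable. A Galilean boost with imaginary velocity opens a gap of size $|\xi|$ and uncovers five fluid modes, for all cutoff potentials $-3<\gamma\le1$. For the nonlinear equation near equilibrium, the hydrodynamic fields become analytic in space, with a lower bound on the radius that covers all Knudsen numbers. They converge exponentially even when the distribution function converges only polynomially. Exponential convergence of the fields also holds for large solutions that approach equilibrium, and near equilibrium for the Landau--Coulomb equation.
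\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{The model}

Let $F(t,x,v)$ be the density of a dilute gas, where $x\in\T^3=(\R/2\pi\mathbb Z)^3$ and $v\in\R^3$. At Knudsen number $\eps\in(0,\infty)$, it solves
\begin{equation}\label{B}\tag{B}
\partial_tF+v\cdot\nabla_xF=\frac1\eps Q(F,F).
\end{equation}
We use the symmetric form of the collision operator,
$$Q(f,g)=\frac12\int_{\R^3\times\mathbb S^2}B\,\big(f'g_*'+f_*'g'-fg_*-f_*g\big)\,dv_*d\sigma .$$
The decorations denote evaluation at $v_*$ and at $v',v_*'=\frac{v+v_*}2\pm\frac{|v-v_*|}2\sigma$. With $\vartheta$ the angle between $\sigma$ and $v-v_*$, the kernel is
$$B=|v-v_*|^\gamma\,b(\cos\vartheta),\qquad -3<\gamma\le1,\qquad 0<\inf b\le\sup b<\infty,$$
and we may take $b$ even. Hard spheres correspond to $\gamma=1$, $b=1$, and soft potentials to $\gamma<0$.

\subsubsection{Equilibria and boosts}
Let $M(v)=(2\pi)^{-3/2}e^{-v\cdot v/2}$. The space of collision invariants is $\mathscr P=\operatorname{Span}(1,v_1,v_2,v_3,|v|^2)$. Write $\tau_af=f(\cdot+a)$ and $M_a=\tau_aM$. For $a\in\R^3$, the Galilean boost
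\begin{equation}\label{boost}
F(t,x,v)\longmapsto F(t,x+ta,v+a)
\end{equation}
preserves \eqref{B}. For $a\in\C^3$, the function $M_a$ of $v\in\R^3$ is still a (complex) equilibrium. We set
$$\lin_a=2Q(M_a,\cdot),\qquad \lin_{\xi,a}=\lin_a-i(v+a)\cdot\xi,$$
and denote the associated semigroup by $S_{\xi,a}$. The index $a$ is dropped when $a=0$. Thus $\lin=2Q(M,\cdot)$, and $\lin_\xi=\lin-iv\cdot\xi$ is the usual linearized operator in Fourier variables.

\subsubsection{Hydrodynamic limits}
For hard potentials and small $\xi$, the operator $\lin_\xi$ has five eigenvalues near $0$, isolated from the rest of its spectrum \cite{EP,Ger}. They describe sound, shear and heat. This is the basis of the spectral derivations of the Navier--Stokes--Fourier system \cite{BU,GT,GL}.

When $\gamma<0$, the collision frequency $\nu(v)\asymp\la v\ra^\gamma$ vanishes at infinity. The essential spectrum is the closure of $\{-\nu(v)-iv\cdot\xi\}$. For $\xi\ne0$ it contains the imaginary axis, as well as the points where the fluid eigenvalues should be. Two questions arise. Do the fluid modes still exist, with a separation from the kinetic part of the dynamics? Do the fluid variables relax exponentially, as the fluid equations predict? We answer both positively for data that are analytic in $v$.

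\subsection{Statement of the main results}

Fix $a_0\in(0,1]$ and $q>2+4\sup b/\inf b$, so that $q>6$. We write $E=L^2(M^{-1/2})$ and $\bE_n=L^\infty(\la v\ra^n)$. The space $\bA_n$ consists of the functions holomorphic in $\{|\im v|<a_0\}$ with
$$\|f\|_{\bA_n}=\sup_{|\im v|<a_0}\la\re v\ra^n|f(v)|<\infty .$$
For functions of $(x,v)$, we use the Wiener norms $\|f\|_{\bW(Y)}=\sum_{k\in\mathbb Z^3}\|\hat f(k)\|_Y$. Throughout, $\vph$ is a fixed polynomial of degree at most $3$, and
$$\mo_\vph(f)=\int_{\R^3}f\vph\,dv .$$
This covers the densities of mass, momentum and energy, and their fluxes.

For $\tilde\xi=\xi/|\xi|$, let $\Pi_{\pm1}$, $\Pi_0$, $\Pi_2$ be the orthogonal projectors of $E$ onto
$$\C\big(|v|^2\mp\sqrt{15}\,\tilde\xi\cdot v\big)M,\qquad \C(|v|^2-5)M,\qquad \{u\cdot v\,M\ |\ u\cdot\xi=0\}.$$
Each is a sum of terms $f\mapsto\mo_p(f)\,pM$ with $p\in\mathscr P$ real. We define $\Pi_{j,a}$ by replacing $p$ and $M$ with $\tau_ap$ and $M_a$. Finally, $\Delta_s=\{\re z>s\}$.

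\begin{theo}\label{T1}
There is $\alpha_0>0$ such that the following holds in $E$ for $0<\alpha\le\alpha_0$ and $a=-i\alpha\tilde\xi$. The constants $r_0,C>0$ in \textnormal{(1)--(3)} may depend on $\alpha$.

\thpart{1}{Spectral gap and expansion of the eigenvalues.} For $0<|\xi|\le r_0$,
$$\Sigma(\lin_{\xi,a})\cap\Delta_{-\alpha|\xi|}=\{\lambda_{-1},\lambda_0,\lambda_1,\lambda_2\}.$$
The $\lambda_j=\lambda_j(|\xi|)$ do not depend on $\alpha$, and
$$\lambda_j=z_j|\xi|-\kappa_j|\xi|^2+o(|\xi|^2),$$
with $z_{\pm1}=\pm i\sqrt{5/3}$, $z_0=z_2=0$ and $\kappa_j>0$.

\thpart{2}{Spectral decomposition.} For these $\xi$, there are projectors $\cP_j$, of ranks $1,1,1,2$, such that $\cP_j\cP_l=0$ for $j\ne l$ and
$$\lin_{\xi,a}\cP_j=\lambda_j\cP_j,\qquad \|\cP_j-\Pi_{j,a}\|\le C|\xi|^{1/2}.$$

\thpart{3}{Splitting of the semigroup.} For these $\xi$ and all $t\ge0$,
$$\Big\|S_{\xi,a}(t)-\sum_{j=-1}^2e^{t\lambda_j}\cP_j\Big\|\le Ce^{-\alpha|\xi|t/2}.$$

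\thpart{4}{Other frequencies.} There are $c,C>0$ such that, whenever $\alpha\le c\min(1,|\xi|)$, we have $\|S_{\xi,a}(t)\|\le Ce^{-\alpha|\xi|t}$.
\end{theo}

The $\lambda_j$ are thus resonances of $\lin_\xi$. They govern the moments of the physical semigroup, also for data with polynomial tails.

\begin{theo}\label{T2}
There are $r_0,c,C>0$ such that, for all $f\in\bA_{q+3}$, $\xi\ne0$ and $t\ge0$,
$$\Big|\mo_\vph\big(S_\xi(t)f\big)-\mathbf 1_{|\xi|\le r_0}\sum_{j=-1}^2e^{t\lambda_j}\mu_j\Big|\le Ce^{-c|\xi|t}\|f\|_{\bA_{q+3}} .$$
The coefficients $\mu_j=\mu_j(\xi,f,\vph)$ satisfy $|\mu_j-\mo_\vph(\Pi_jf)|\le C|\xi|\,\|f\|_{\bA_{q+3}}$.
\end{theo}

We turn to the nonlinear equation. A datum $F_0=M+f_0$ is called \emph{normalized} if $\iint f_0\,p\,dx\,dv=0$ for all $p\in\mathscr P$.

\begin{theo}\label{T3}
There are $\eta,c,C>0$, independent of $\eps\in(0,\infty)$, with the following property. If $F_0=M+f_0$ is normalized and
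$$\delta:=\|f_0\|_{\bW(\bA_{q+2})}\le\eta\min(1,\eps),$$
then \eqref{B} has a global solution $F=M+f$ with $\|f(t)\|_{\bW(\bE_q)}\le C\delta$, unique among small solutions. For all $t\ge0$, it satisfies
\begin{equation}\label{radius}
\sum_{k\in\mathbb Z^3}e^{cR_\eps(t)|k|}\big|\mo_\vph\big(\hat f(t,k)\big)\big|\le C\delta,\qquad R_\eps(t)=\min\big(t,\sqrt{\eps t}+\eps t\big).
\end{equation}
In particular, the densities of mass, momentum and energy converge to their equilibrium values at the rate $e^{-c\min(1,\eps)t}$.
\end{theo}

For large data, set $m_\beta=\la v\ra^{q+2}e^{\beta\la v\ra^2}$. Here $\beta\ge0$ is arbitrary if $\gamma\le0$, and $\beta>0$ if $\gamma>0$.

\begin{theo}\label{T4}
Let $\eps=1$ and let $F$ solve \eqref{B} on $[0,T_*)$. Assume that each $\hat F_0(k)$ is holomorphic in $\{|\im v|<a_0\}$ and that, for every $T<T_*$,
$$\sum_k\sup_{|\im v|<a_0}m_\beta(\re v)|\hat F_0(k,v)|+\sum_k\sup_{t\le T}\|\hat F(t,k)\|_{L^\infty(m_\beta)}<\infty .$$

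\thpart{1}{Analytic smoothing.} For each $T<T_*$, there are $c,C>0$ such that
\begin{equation}\label{large}
\sum_ke^{ct|k|}\big|\mo_\vph\big(\hat F(t,k)\big)\big|\le C,\qquad 0\le t\le T .
\end{equation}

\thpart{2}{Exponential relaxation.} Suppose also that $T_*=\infty$, that $F_0$ is normalized, and that $\liminf_{t\to\infty}\|F(t)-M\|_{\bW(\bE_{q+2})}=0$. Then \eqref{large} holds for all $t\ge0$ with fixed $c$ and $C$.
\end{theo}

The mechanism does not rely on the cutoff. We show this on the Coulomb case.

\begin{theo}\label{T5}
Take $\eps=1$, and replace $Q$ in \eqref{B} by the Landau--Coulomb operator. Let $F_0=M+f_0\ge0$ be normalized, with each $\hat f_0(k)$ holomorphic in $\{|\im v|<a_0\}$. If
$$\sum_k\sup_{|\im v|<a_0}M(\re v)^{-3/4}|\hat f_0(k,v)|$$
is small enough, then the global solution of \cite{DLSS} satisfies \eqref{large} for all $t\ge0$.
\end{theo}

\begin{rems}\
\begin{itemize}
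\item No analyticity in $x$ is assumed. For instance, any local Maxwellian with $\mathcal C^4$ fields and positive temperature is an admissible datum in Theorem~\ref{T4}, for $\beta$ small.

\item For $\gamma<0$, the solution itself need not converge exponentially. Let $n\ge q+2$, and let $p_n$ be the probability density proportional to $(n-5+|v|^2)^{-n/2}$. For small $\delta_0>0$, Theorem~\ref{T3} applies to
$$F_0=(1+\delta_0\cos x_1)\big((1-\delta_0)M+\delta_0p_n\big).$$
The solution is nonnegative. Dropping the gain term gives $F\ge c\la v\ra^{-n}e^{-Ct\nu(v)}$. Looking at $|v|\asymp t^{1/|\gamma|}$, we find $\|F(t)-M\|_{L^1}\ge ct^{-(n-3)/|\gamma|}$ for large $t$.

\item For $\eps\ge1$, \eqref{radius} is the exponential phase mixing of free transport, and it persists for all times. For $\eps\le1$, in the Navier--Stokes time $t'=\eps t$, we have $R_\eps\asymp\sqrt{t'}+t'$ as soon as $t'\ge\eps^2$. The smoothing of the fluid equations \cite{FT} therefore holds at the kinetic level, uniformly in $\eps$.

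\item Two limitations should be stressed. Nothing is claimed for data that are not analytic in $v$. In Theorem~\ref{T4}, the bounds on $F$ and its approach to equilibrium are assumptions. For $\gamma\le0$, they hold for the uniformly smooth solutions studied in \cite{DV}.
\end{itemize}
\end{rems}

\subsection{Method of proof and state of the art}

The fluid eigenvalues were constructed by Ellis and Pinsky \cite{EP} for hard and Maxwellian potentials. For hard spheres, Gervais \cite{Ger} extended the theory to polynomial weights, using the enlargement method of \cite{GMM}. Gervais and Lods \cite{GL} gave a general version that assumes a spectral gap.

For soft potentials, Caflisch \cite{Caf} and Strain and Guo \cite{SG} obtained stretched exponential rates on the torus. Cao \cite{Cao} treated polynomial tails. In the whole space, the low frequency analysis of Ukai and Asano \cite{UA} and of Yang and Yu \cite{YY} leads to algebraic decay. Deng and Duan \cite{DD} found exponential decay in bounded domains with inflow conditions, where fast particles can leave. For large smooth solutions on the torus, Desvillettes and Villani \cite{DV} proved the rate $O(t^{-\infty})$.

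The closest nonlinear results use the generator $t\nabla_x+\nabla_v$ of the boosts. These are the works of Chaturvedi, Luk and Nguyen \cite{CLN} and of Bedrossian, Coti Zelati and Dolce \cite{BCD}. They concern non-cutoff or Landau collisions at large Knudsen number. They give polynomial phase mixing, combined on the torus with stretched exponential decay. To our knowledge, no exponential rate was known for the hydrodynamic fields of \eqref{B} on the torus with $\gamma<0$, nor a continuation of the fluid modes into the essential spectrum.

Our proofs give the boost a complex velocity. At the linear level, $a=-i\alpha\tilde\xi$ moves the transport term to the left by $\alpha|\xi|$. It also perturbs $\lin$, but only by $O(\alpha)$ in the norm that $\lin$ dissipates, and this requires no gap. At the nonlinear level, a boosted solution is a complex solution of the same equation. It is enough to know that it stays \emph{bounded}, because its moments are the physical ones multiplied by $e^{itk\cdot a}$.

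Several ingredients are borrowed. Complex deformation comes from the theory of resonances \cite{AC} and, in kinetic theory, from Landau damping \cite{Deg,MV}. Obtaining analyticity from a symmetry with a complex parameter is the trick of \cite{An}. We also use Kawashima's compensator \cite{Kaw} and a splitting in the style of \cite{GMM}.

\subsection{Outline of the paper}

Section 2 contains the estimates on $Q$, the boost identity and a hypocoercive bound. Section 3 reduces the eigen problem to a $5\times5$ matrix. Section 4 completes the proofs of Theorems~\ref{T1} and~\ref{T2}. Theorems~\ref{T3}--\ref{T5} are proved in Section 5. The appendix states the results we quote on semigroups and on the Landau operator.

\subsection{Notations and definitions}

All functions are complex valued, and $\|f\|_{L^p(m)}=\|mf\|_{L^p}$. The norm and inner product of $E$ are $\|\cdot\|$ and $\la\cdot,\cdot\ra$. We set $\nu=\int BM_*\,dv_*d\sigma$, and $E_\pm=L^2(\nu^{\pm1/2}M^{-1/2})$ with norms $\|\cdot\|_\pm$.

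The orthogonal projector onto $\cN=M\mathscr P$ is $P$, and $f^\perp=P^\perp f=f-Pf$. Since $P$ is given by moments, it is also defined on $\bE_q$. For a weight $m$ and a time interval $(0,T)$, we write
$$N_p(f)=\operatorname*{ess\,sup}_v\ m(v)\,\|f(\cdot,v)\|_{L^p(0,T)}.$$
Unless another weight is specified, $m=\la v\ra^q$. Boltzmann equations are understood in integral form, for each Fourier mode and almost every $v$.

\section{General properties of the linearized operator}

We recall some classical facts \cite{Grad,Guo3,Mou}. One has $\nu\asymp\la v\ra^\gamma$, and $\nu/|v|^\gamma\to\int b\,d\sigma$ at infinity. Writing $Q^+(f,g)=\int Bf'g'_*$, one has
$$\lin=-\nu+K,\qquad Kf=2Q^+(f,M)-M\int Bf_*,$$
and both parts of $K$ are bounded on $E$. The operator $\lin$ is self-adjoint with kernel $\cN$, and for some $c_0>0$
\begin{equation}\label{coer}
-\la\lin f,f\ra\ge c_0\|f^\perp\|_+^2 .
\end{equation}
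Since $q>6$, the conservation laws $PQ(f,g)=0$ hold for $f,g\in\bE_q$.

\subsection{Decomposition of the operator}

Let $\bar Q$ be the operator $Q$ with all signs replaced by $+$.

\begin{lem}\label{Lsplit}\
\begin{enumerate}
\item If $m=\la v\ra^n$ with $n\ge q$, or if $m=M^{-3/4}$, then $\bar Q(1/m,1/m)\le C\nu/m$.
\item If $|g|\le M^{3/4}$, then $\|Q(g,f)\|_-\le C\|f\|_+$.
\item We can write $K=\cA+K_1$, where $\cA$ has a bounded and compactly supported kernel, and $|K_1f|\le\bar K|f|$ for a positive integral operator $\bar K$. There is $\varkappa<1$ such that $\bar K(1/m)\le\varkappa\nu/m$ for both $m=\la v\ra^q$ and $m=M^{-3/4}$.
\end{enumerate}
\end{lem}

\begin{proof}
\step{1}{Pointwise bounds}
In (1), the Gaussian case follows from the conservation of energy, and the loss terms are immediate. For the gain term we use Carleman's representation, with $y=v_*'$ and $z=v'$:
$$Q^+(f,g)(v)=4\int_{\R^3}\frac{g(y)}{|y-v|}\int_{H_y}b\,|y-z|^{\gamma-1}f(z)\,dz\,dy .$$
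Here $H_y$ is the plane through $v$ orthogonal to $y-v$. On this plane, $|y-z|\ge|y-v|$ and $|z|^2\ge|v|^2-|y|^2$.

Take $f=\la\cdot\ra^{-n}$, $g\ge0$ and $|v|\ge1$. The region $|y|\le|v|/2$ then contributes at most
\begin{equation}\label{carl}
\frac{8\pi\sup b}{n-2}\int_{|y|\le|v|/2}g(y)\,|v-y|^{\gamma-2}\big(\la v\ra^2-|y|^2\big)^{1-n/2}dy .
\end{equation}
For $g=\la\cdot\ra^{-n}$ this is $O(\la v\ra^{\gamma-n})$. The region $|v'|\le|v|/2$ is symmetric. In the remaining region, and for $|v|\le1$, we have $\la v'\ra\la v'_*\ra\ge c\la v\ra\la v_*\ra$. This proves (1).

\step{2}{The Gaussian $L^2$ bound}
Write $\tilde f=M^{-1/2}f$. Then $\la Q(g,f),h\ra$ is a combination of integrals of $B\,M_*^{1/2}\,\overline{\tilde h}$ against $\tilde f'\tilde g'_*$, $\tilde f'_*\tilde g'$, $\tilde f\tilde g_*$ and $\tilde f_*\tilde g$. By the Cauchy--Schwarz inequality and the collisional changes of variables, each is at most
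$$\Big(\int B|\tilde f|^2|\tilde g_*|^2\Big)^{1/2}\Big(\int BM_*|\tilde h|^2\Big)^{1/2}\le C\|f\|_+\|h\|_+ .$$

\step{3}{Large velocities}
Let $g=M$ and $n=q$. By dominated convergence, \eqref{carl} is equivalent to $\frac{8\pi\sup b}{q-2}|v|^{\gamma-q}$ as $|v|\to\infty$. For $|y|>|v|/2$ we have $M(y)\le C\la v\ra^{-1}\la y\ra^{-q}$, so by (1) this region is negligible. Hence, for $m=\la v\ra^q$,
$$\limsup_{|v|\to\infty}\ \frac m\nu\Big(2Q^+(1/m,M)+M\int\frac B{m_*}\Big)\le\frac{4\sup b}{(q-2)\inf b}<1 .$$
For $m=M^{-3/4}$ the same limit is $0$. Indeed, $m\,Q^+(1/m,M)=\int BM_*^{3/4}(M'_*)^{1/4}$. The region $|v_*|>R$ contributes at most $\nu$ times a quantity that vanishes as $R\to\infty$. For $|v_*|\le R$, we have $|v_*'|\ge|v-v_*|\sin(\vartheta/2)-R\to\infty$ whenever $\vartheta\ne0$.

\step{4}{Truncation}
Define $\cA$ by restricting the integrals in $K$ to the set
$$\{|v|\le1/\delta,\ |v_*|\le1/\delta,\ |v'-v|\ge\delta\}.$$
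On this set $|v-v_*|\ge\delta$. Carleman's representation, with $v'$ as outer variable, shows that $\cA$ has a bounded and compactly supported kernel.

Let $\bar K$ be the integral over the complement, with positive signs. Step 3 gives the required bound outside a ball that does not depend on $\delta$. In that ball, the integrand of $\bar K(1/m)$ is at most $CB\la v_*\ra^{-q}$. Thus $\bar K(1/m)\to0$ uniformly there as $\delta\to0$.
\end{proof}

For $a\in\C^3$ with $|a|\le1$, we have $|M_a-M|\le C|a|M^{3/4}$. Lemma~\ref{Lsplit} and Minkowski's inequality then give
\begin{gather}
\|(\lin_a-\lin)f\|_-\le C|a|\,\|f\|_+,\label{La}\\
N_p\big(\nu^{-1}Q(f,g)\big)\le CN_\infty(f)N_p(g),\qquad 1\le p\le\infty .\label{bil}
\end{gather}

\subsection{The semigroup and the boost identity}

\begin{lem}\label{Levol}
Let $m=\la v\ra^q$ or $m=M^{-3/4}$, let $a\in\C^3$ be small, and let $T<\infty$. If $f_0\in L^\infty(m)$ and $N_\infty(h)<\infty$, then the problem
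$$\partial_tf+iv\cdot\xi f=\lin_af+\nu h,\qquad f(0)=f_0,$$
has a unique solution with $N_\infty(f)<\infty$, and it is holomorphic in $a$. The same holds with $\lin_a-\cA$ in place of $\lin_a$. In that case, uniformly in $T$, $\xi$ and $a$,
\begin{equation}\label{Bsg}
N_p(f)\le C\big(\|\nu^{-1/p}f_0\|_{L^\infty(m)}+N_p(h)\big),\qquad1\le p\le\infty .
\end{equation}
\end{lem}

\begin{proof}
Write $\lin_a=-\nu+K_1+(\lin_a-\lin)+\cA$, and use Duhamel's formula for $e^{-t(\nu+iv\cdot\xi)}$. For each $v$, the function $\nu e^{-\nu t}$ has integral $1$ in time. By Young's and Minkowski's inequalities, the term $K_1+(\lin_a-\lin)$ contributes an operator of norm at most $\varkappa+C|a|<1$ for $N_p$. This proves \eqref{Bsg}.

If $f$ is measured by $N_\infty(e^{-\mu t}f)$, the term $\cA$ contributes a further $C/\mu$. We conclude by a Neumann series, for $\mu$ large.
\end{proof}

This defines $S_{\xi,a}(t)$ on $\bE_q$. For purely imaginary $a$, we have $|M_a|=e^{|a|^2/2}M$. On $E$, the operator $\lin_{\xi,a}$ is then a bounded perturbation of the multiplication by $-\int B(M_a)_*-i(v+a)\cdot\xi$. For small $a$, it generates a $\mathcal C^0$-semigroup, with domain
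$$\mathrm D=\{f\in E\ |\ (\nu+|v\cdot\xi|)f\in E\}\subset E_+ .$$
Suppose that the datum and the source lie in $L^\infty(M^{-3/4})$. Then the solution given by Lemma~\ref{Levol} for that weight is a solution both in $E$ and in $\bE_q$. The two notions therefore agree.

\begin{lem}\label{Lboost}
For $f\in\bA_q$ and small $a\in\C^3$ with $|a|<a_0$,
$$\mo_\vph\big(S_\xi(t)f\big)=\mo_{\tau_a\vph}\big(S_{\xi,a}(t)\tau_af\big).$$
\end{lem}

\begin{proof}
For real $a$, the operator $Q$ commutes with $\tau_a$. Uniqueness gives $\tau_aS_\xi(t)f=S_{\xi,a}(t)\tau_af$, and the identity is a change of variables. By Cauchy's formula, $a\mapsto\tau_af$ is holomorphic with values in $\bE_q$. The right-hand side is therefore holomorphic in $a$. It is constant on real $a$, hence constant.
\end{proof}

The same argument shows that $\mo_{\tau_a\vph}(\tau_af)=\mo_\vph(f)$ for complex $a$. We will use this without comment.

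\subsection{A hypocoercive estimate}

\begin{lem}\label{Lhypo}
Let $s=\min(1,|\xi|)>0$, and let $\partial_tf=\lin_\xi f+g$, with $f$ and $g$ bounded in $L^\infty(M^{-3/4})$ on $(0,T)$. Then, uniformly in $T$ and $\xi$,
$$\sup_t\|f\|^2+\int_0^T\big(\|f^\perp\|_+^2+s^2\|Pf\|^2\big)\le C\|f(0)\|^2+C\int_0^T\big(\|g^\perp\|_-^2+s^{-2}\|Pg\|^2\big).$$
If $\xi=0$, $Pf(0)=0$ and $Pg=0$, the same holds with $s=1$.
\end{lem}

\begin{proof}
The last statement follows from \eqref{coer}, since $Pf=0$ in that case. Otherwise, rotate so that $\xi=(r,0,0)$. Put
$$\Psi f=P^\perp(v_1Pf),\qquad \rho=\int f,\qquad u=\int v_1f .$$
The only $p\in\mathscr P$ with $v_1p\in\mathscr P$ are the constants. Hence $\|\Psi f\|\asymp\|Pf-\rho M\|$.

Set $X=\|Pf\|+\|f^\perp\|_+$. The transport term $-irv_1f$ contributes to the time derivative
\begin{align*}
\text{of }\re\la f,i\Psi f\ra:&\quad\text{at most }-r\|\Psi f\|^2+CrX\|f^\perp\|_+,\\
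\text{of }\re(u\,\overline{i\rho}):&\quad\text{at most }-r|\rho|^2+Cr|\rho|\big(\|\Psi f\|+\|f^\perp\|_+\big)+Cr\|\Psi f\|^2 .
\end{align*}
Let $I$ be the first quantity plus a small multiple of the second. Then $|I|\le C\|f\|^2$. Using $\|\lin f\|_-\le C\|f^\perp\|_+$, we get
$$\dot I\le-cr\|Pf\|^2+Cr\|f^\perp\|_+^2+CX\big(\|f^\perp\|_++\|g^\perp\|_-+\|Pg\|\big).$$
Now differentiate $\|f\|^2+\eta s^2r^{-1}I$, with $\eta$ small. Since $s^2/r\le s\le1$, the result follows from \eqref{coer} and Young's inequality.
\end{proof}

\section{The eigen problem for small $\xi$}

By rotation, we take $\xi=(r,0,0)$ and $a=(-i\alpha,0,0)$. Write $w=v+a$ and
$$\Lambda=\lin_{\xi,a}=\lin_a-irw_1=\lin_a-irv_1-\alpha r .$$
Let $(p_i)$ be a real basis of $\mathscr P$, orthonormal in $L^2(M\,dv)$. Define $J:\C^5\to E$ and $J':E\to\C^5$ by
$$Jc=\sum_ic_i\,p_i(w)M(w),\qquad J'f=\Big(\int f\,p_i(w)\,dv\Big)_i .$$
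Gaussian integrals are invariant under complex shifts. So $J'J=\mathrm{Id}$, and $A=J'w_1J$ is the real symmetric matrix $(\int v_1p_ip_jM)$. We also have $\lin_aJ=0$, $J'\lin_a=0$ and $\ker J'=\cN^\perp$.

Let $\Pi^\perp=1-JJ'$. In the decomposition $E=J\C^5\oplus\cN^\perp$,
\begin{equation}\label{block}
\Lambda=\begin{pmatrix}-irA&-ir\Psi'\\-ir\Psi&\mathcal T\end{pmatrix},
\end{equation}
where $\Psi=\Pi^\perp w_1J$, $\Psi'=J'w_1$ and $\mathcal T=\lin_a-ir\Pi^\perp w_1$. Thanks to the Gaussian factors, $\Psi$ is bounded into $E$ and $E_-$, and $\Psi'$ is bounded on $E$ and $E_+$.

\begin{lem}\label{Lred}
Let $\alpha\ge0$ and $r>0$ be small, and let $\re z>-\alpha$. Then $G=(rz-\mathcal T)^{-1}$ exists on $\cN^\perp$, and $D(z,r)=\Psi'G\Psi$ is holomorphic in $z$ and uniformly bounded. Put
$$\cM=z+iA+rD(z,r).$$
Then $rz\in\Sigma(\Lambda)$ if and only if $\det\cM=0$. Otherwise,
\begin{equation}\label{schur}
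r(rz-\Lambda)^{-1}=rG\Pi^\perp+(J-irG\Psi)\,\cM^{-1}\,(J'-ir\Psi'G\Pi^\perp).
\end{equation}
If $\alpha>0$ and $\re z\ge-\alpha/2$, then
\begin{equation}\label{Gb}
r\|G\|_{E\to E}+r^{1/2}\big(\|G\|_{E_-\to E}+\|G\|_{E\to E_+}\big)+\|G\|_{E_-\to E_+}\le C_\alpha .
\end{equation}
Finally, $\|S_{\xi,a}(t)\|\le Ce^{Crt}$.
\end{lem}

\begin{proof}
The off-diagonal part of \eqref{block} is bounded, with norm $O(r)$. So the diagonal part is a generator, and $\mathcal T$ generates a semigroup on $\cN^\perp$. For $f\in\mathrm D\cap\cN^\perp$, \eqref{coer} and \eqref{La} give
$$\re\la\mathcal Tf,f\ra\le-(c_0-C\alpha-Cr)\|f\|_+^2-\alpha r\|f\|^2 .$$
The term $Cr\|f\|_+^2$ comes from $JJ'w_1$. For small $\alpha$ and $r$, the operator $\mathcal T+\alpha r$ is therefore dissipative. This gives the growth bound and the existence of $G$. Moreover, $f=Gg$ satisfies
$$r(\re z+\alpha)\|f\|^2+\tfrac{c_0}2\|f\|_+^2\le|\la g,f\ra| .$$
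This implies \eqref{Gb}. It also gives $\|G\|_{E_-\to E_+}\le C$ on all of $\Delta_{-\alpha}$, whence the bound on $D$.

The equation $(rz-\Lambda)(Jc+f)=Je+g$, with $f,g\in\cN^\perp$, is equivalent to
$$f=Gg-irG\Psi c,\qquad r\cM c=e-ir\Psi'Gg .$$
This proves the remaining statements.
\end{proof}

\begin{lem}\label{Llim}
The matrix $D(z,r)$ is the analytic continuation to $\Delta_{-\alpha}$ of the one obtained for $\alpha=0$. As $r\to0$, it converges locally uniformly on $\Delta_{-\alpha}$ to a constant matrix $D_0$. Moreover, $D_0c\cdot\bar c>0$ unless $\sum c_ip_i$ is constant.
\end{lem}

\begin{proof}
For large $\re z$, the matrix $(r\cM)^{-1}=J'(rz-\Lambda)^{-1}J$ is the Laplace transform of $J'S_{\xi,a}(t)J$. By Lemma~\ref{Lboost}, the latter does not depend on $\alpha$. This is the first claim.

By Vitali's theorem, it suffices to prove the convergence for $\alpha=0$ and $\re z>0$. The functions $f_r=G\Psi c$ are bounded in $E_+$ and satisfy
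$$rzf_r+irP^\perp(v_1f_r)-\lin f_r=\Psi c .$$
Test this equation with compactly supported functions. Every weak limit $f\in E_+$ then satisfies $Pf=0$ and $-\lin f=\Psi c$. By \eqref{coer}, this determines $f$. Hence $D(z,r)c\to D_0c:=\Psi'f$, and
$$D_0c\cdot\bar c=\la f,\Psi c\ra\ge c_0\|f\|_+^2 .$$
This is positive unless $\Psi c=0$, that is, unless $\sum c_ip_i$ is constant.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T1}, points \textnormal{(1)} and \textnormal{(2)}]
\step{1}{Block decomposition}
The orthogonal maps that fix the first axis pointwise commute with $\Lambda$. Write $E=E_\parallel\oplus E_\perp$, where $E_\parallel$ consists of the invariant functions. Accordingly, $\cM$ has two diagonal blocks. The first acts on the span of $1,v_1,|v|^2$. The second acts on the span of $v_2,v_3$, and is scalar by symmetry.

On the first block, $-iA$ has the simple eigenvalues $z_{-1},z_0,z_1$. On the second, it vanishes. If $\pi_j$ are the corresponding projectors of $\C^5$, then $J\pi_jJ'=\Pi_{j,a}$. Let $e_j$ be a unit vector in the range of $\pi_j$.

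\step{2}{The eigenvalues}
Since $A$ is symmetric and $D$ is bounded, the zeros of $\det\cM$ in $\Delta_{-\alpha}$ lie within $Cr$ of the $z_j$. Let $\Gamma_j$ be the circle of center $z_j$ and radius $\alpha/4$, and let $r$ be small.

By Rouch\'e's theorem, the determinant of the first block has exactly one zero $\zeta_j$ inside $\Gamma_j$ for $j=0,\pm1$, and it is simple. The scalar block has exactly one zero $\zeta_2$, also simple. Set $\lambda_j=r\zeta_j$. By Lemma~\ref{Llim}, these numbers do not depend on $\alpha$.

Let $c$ be a unit null vector of the relevant block at $\zeta_j$, with $c=e_2$ if $j=2$. Up to a phase, $c\to e_j$ as $r\to0$. Pairing $\cM c=0$ with $e_j$ gives
$$\zeta_j=z_j-r\kappa_j+o(r),\qquad \kappa_j=D_0e_j\cdot\bar e_j>0 .$$

\step{3}{The projectors}
Let $\cP_j$ be the integral of $\frac1{2i\pi}r(rz-\Lambda)^{-1}$ along $\Gamma_j$. We take it on $E_\parallel$ for $j=0,\pm1$ and on $E_\perp$ for $j=2$, and extend it by $0$. These are mutually annihilating projectors. The poles of \eqref{schur} are simple, so $\Lambda\cP_j=\lambda_j\cP_j$.

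On $\Gamma_j$, we have $\cM^{-1}=(z+iA)^{-1}+O(r)$. The first term of \eqref{schur} is holomorphic inside $\Gamma_j$. With \eqref{Gb}, we obtain
\begin{equation}\label{proj}
\|\cP_j-\Pi_{j,a}\|_{E\to E}\le C_\alpha r^{1/2},\qquad \|\cP_j-\Pi_{j,a}\|_{E_-\to E_+}\le C_\alpha r .
\end{equation}
For small $r$, the first bound shows that $\cP_j$ and $\Pi_{j,a}$ have the same rank.
\end{proof}

\section{Exponential decay of the semigroup}

\begin{proof}[Proof of Theorem~\ref{T1}, points \textnormal{(3)} and \textnormal{(4)}]
\step{1}{Small $\xi$}
By \eqref{schur} and \eqref{Gb}, the resolvent of $\Lambda/r$ is bounded by $C_\alpha$ on the part of $\Delta_{-\alpha/2}$ outside the circles $\Gamma_j$. Its restriction to the kernel of $\sum\cP_j$ is holomorphic inside these circles. By the maximum principle, this restriction is bounded by $C_\alpha$ on all of $\Delta_{-\alpha/2}$.

The semigroup generated by $\Lambda/r$ is bounded by $Ce^{Ct}$. Proposition~\ref{GP} now gives (3), with a constant independent of $r$.

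\step{2}{Other frequencies}
Take $f_0\in L^\infty(M^{-3/4})$. The function $f=e^{\alpha|\xi|t}S_{\xi,a}(t)f_0$ solves $\partial_tf=\lin_\xi f+g$ with $g=(\lin_a-\lin)f$. We have $Pg=0$ and, by \eqref{La},
$$\|g\|_-\le C\frac\alpha s\big(\|f^\perp\|_++s\|Pf\|\big),\qquad s=\min(1,|\xi|).$$
If $\alpha/s$ is small, this term is absorbed in Lemma~\ref{Lhypo}. Thus $\|f(t)\|\le C\|f_0\|$, and (4) follows by density.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T2}]
Assume $\|f\|_{\bA_{q+3}}=1$, and put $r=|\xi|$ and $a=-i\alpha\tilde\xi$, with $\alpha<a_0$ small. By Lemma~\ref{Lboost}, we must estimate $\mo_{\tau_a\vph}(g)$, where $g=S_{\xi,a}(t)\tau_af$. The functional $\mo_{\tau_a\vph}$ is bounded on $\bE_q$, $E$ and $E_+$.

\step{1}{Enlargement}
Let $g_1$ solve $\partial_tg_1=(\lin_{\xi,a}-\cA)g_1$ with $g_1(0)=\tau_af$. Since $\nu^{-1}\le C\la v\ra^3$, \eqref{Bsg} gives, on $(0,\infty)$,
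$$N_\infty(e^{\alpha rt}g_1)+N_1(e^{\alpha rt}g_1)\le C .$$
As $\cA$ has a bounded and compactly supported kernel, it follows that
$$\int_0^\infty e^{\alpha rs}\big(\|\cA g_1(s)\|+\|\cA g_1(s)\|_-\big)\,ds\le C .$$
The remainder $g_2=g-g_1$ is $\int_0^tS_{\xi,a}(t-s)\cA g_1(s)\,ds$, and it lies in $E$.

\step{2}{Small $\xi$}
Fix $\alpha$, and take $r_0$ from Theorem~\ref{T1}. For $r\le r_0$, put
$$h_j=\int_0^\infty e^{-\lambda_js}\cA g_1(s)\,ds,\qquad \mu_j=\mo_{\tau_a\vph}(\cP_jh_j).$$
Since $\re\lambda_j>-\alpha r$, Theorem~\ref{T1}(3) and Step 1 give
$$\Big\|g_2(t)-\sum_je^{t\lambda_j}\cP_jh_j\Big\|\le Ce^{-\alpha rt/2}.$$
This is the required decay.

To compute $\mu_j$, note that $\partial_tJ'g_1=-J'\cA g_1-irJ'w_1g_1$. Hence
$$J'h_j=J'\tau_af-\int_0^\infty e^{-\lambda_js}J'(\lambda_j+irw_1)g_1\,ds=J'\tau_af+O(r).$$
By \eqref{proj}, $\mu_j=\mo_{\tau_a\vph}(\Pi_{j,a}\tau_af)+O(r)=\mo_\vph(\Pi_jf)+O(r)$.

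\step{3}{Large $\xi$}
For $r>r_0$, repeat Step 1 with a smaller fixed $\alpha\le c\min(1,r_0)$. Theorem~\ref{T1}(4) gives $\|g_2(t)\|\le Ce^{-\alpha rt}$.
\end{proof}

\section{Exponential relaxation for the nonlinear equation}

\subsection{Stability of the complex Maxwellians}

In this subsection, time is measured in units of $\eps$. The Fourier mode $k$ then has frequency $\xi=\eps k$. For $T\in(0,\infty]$, set
$$\varsigma=\min\big(1,\eps+T^{-1/2}\big).$$

\begin{lem}\label{Lmax}
Let $\xi=\eps k$ and $\partial_tf=\lin_\xi f+\nu h$ on $(0,T)$, with $P(\nu h)=0$ and $f(0)=f_0$. If $k=0$, assume also that $Pf_0=0$. Then, uniformly in $\eps$, $k$ and $T$,
$$N_\infty(f)+\varsigma N_2(f)\le CY,\qquad Y=\|f_0\|_{\bE_{q+2}}+N_\infty(h)+N_2(h).$$
\end{lem}

\begin{proof}
We may assume $T<\infty$. Let $s=\min(1,|\xi|)$ if $k\ne0$, and $s=1$ if $k=0$. We have $s\ge\min(1,\eps)$ and $N_2\le T^{1/2}N_\infty$. It is therefore enough to bound $N_\infty(f)+sN_2(f)$.

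\step{1}{The polynomial part}
Let $f_1$ solve the same problem with $\lin-\cA$ in place of $\lin$. By \eqref{Bsg}, $N_\infty(f_1)+N_2(f_1)\le CY$. The difference $f_2=f-f_1$ solves
$$\partial_tf_2=\lin_\xi f_2+\cA f_1,\qquad f_2(0)=0,$$
so it lies in $L^\infty(M^{-3/4})$.

\step{2}{The Gaussian part}
If $|\xi|>1$, put $\Phi=f_2$ and $g=\cA f_1$. If $|\xi|\le1$, put $\Phi=f_2+Pf_1$ and
$$g=P^\perp\cA f_1+i(v\cdot\xi)Pf_1-iP(v\cdot\xi f_1).$$
Since $\partial_tPf_1=-P\cA f_1-iP(v\cdot\xi f_1)$, in both cases $\partial_t\Phi=\lin_\xi\Phi+g$ and
$$\|g^\perp\|_-+s^{-1}\|Pg\|\le C\int\la v\ra^3|f_1|\,dv .$$
The $L^2_t$ norm of the right-hand side is at most $CN_2(f_1)$. If $k=0$, then $Pg=0$ and $P\Phi(0)=0$. Lemma~\ref{Lhypo} yields
$$\|\Phi\|_{L^\infty_tE}+s\|\Phi\|_{L^2_tE_+}\le CY .$$

\step{3}{Conclusion}
The function $f-\Phi$ is $f_1$ or $f_1-Pf_1$. The kernel of $\cA$ is bounded and compactly supported, so Steps 1 and 2 give
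$$N_\infty(\nu^{-1}\cA f)+sN_2(\nu^{-1}\cA f)\le CY .$$
We conclude by applying \eqref{Bsg} to $f$, with source $\nu h+\cA f$.
\end{proof}

Define
$$\|g\|_\infty=\sum_kN_\infty(\hat g(k)),\qquad \|g\|_X=\|g\|_\infty+\varsigma\sum_kN_2(\hat g(k)).$$

\begin{prop}\label{Pstab}
There are $c_1,c_2,C>0$, independent of $\eps$ and $T$, with the following properties. Let $a\in\C^3$, and let $g_0$ satisfy $P\hat g_0(0)=0$ and
$$|a|+\|g_0\|_{\bW(\bE_{q+2})}<c_2\varsigma .$$
Then \eqref{B} has a solution $M_a+g$ on $(0,T)$ with $g(0)=g_0$ and
$$\|g\|_X\le C\|g_0\|_{\bW(\bE_{q+2})}\le c_1/2 .$$
It depends holomorphically on $(a,g_0)$. Moreover, two solutions $M_a+g$ and $M_a+g'$ on a time interval, with the same datum and $\|g\|_\infty,\|g'\|_\infty\le c_1$, coincide.
\end{prop}

\begin{proof}
Since $Q(M_a,M_a)=0$, the equation for the mode $k$ is
$$\partial_t\hat g=\lin_\xi\hat g+\nu\hat h,\qquad \nu h=2Q(M_a-M,g)+Q(g,g).$$
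We have $P(\nu h)=0$. By \eqref{bil} and Young's inequality for convolutions on $\mathbb Z^3$,
$$\sum_k\big(N_\infty(\hat h)+N_2(\hat h)\big)\le C\varsigma^{-1}\big(|a|+\|g\|_X\big)\|g\|_X,$$
with the corresponding bound for differences. By Lemma~\ref{Lmax}, the Picard scheme is a contraction on a ball of radius $Cc_2\varsigma$, if $c_2$ is small. The iterates are holomorphic in $(a,g_0)$ and converge uniformly, so the limit is holomorphic.

For uniqueness, $d=g-g'$ solves the equation of Lemma~\ref{Levol} with source $Q(g+g',d)$. As in that lemma,
$$\|e^{-\mu t}d\|_\infty\le\big(\varkappa+C|a|+Cc_1+C/\mu\big)\|e^{-\mu t}d\|_\infty .$$
Thus $d=0$ if $c_1$ and $c_2$ are small.
\end{proof}

\subsection{Boosted solutions}

\begin{proof}[Proof of Theorem~\ref{T3}]
Proposition~\ref{Pstab} with $a=0$ and $T=\infty$ gives the solution $F=M+f$, with $\|f\|_\infty\le C\delta$.

We return to the time variable of \eqref{B}. Fix $t>0$ and take $T=t/\eps$, so that $t\varsigma=R_\eps(t)$. Let $|a|<c\varsigma$, with $c$ small. The datum $\tau_af_0$ is holomorphic in $a$, has norm at most $C\delta$ in $\bW(\bE_{q+2})$, and satisfies $P\tau_a\hat f_0(0)=0$. Proposition~\ref{Pstab} provides a holomorphic family of solutions $M_a+g_a$ up to time $t$, with $g_a(0)=\tau_af_0$ and $\|g_a\|_\infty\le C\delta$.

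For real $a$, the boost \eqref{boost} of $F$ solves the same problem. It belongs to the uniqueness class if $\eta$ is small. So $\hat g_a(t,k,v)=e^{itk\cdot a}\hat f(t,k,v+a)$, and therefore
\begin{equation}\label{key}
e^{itk\cdot a}\,\mo_\vph\big(\hat f(t,k)\big)=\mo_{\tau_a\vph}\big(\hat g_a(t,k)\big).
\end{equation}
Both sides are holomorphic in $a$. Hence \eqref{key} holds on the complex ball $|a|<c\varsigma$.

Choose for $a$ the six vectors $\pm\frac i2c\varsigma\,\mathbf e_l$, where $(\mathbf e_l)$ is the canonical basis. For each $k$, one of them gives $|e^{itk\cdot a}|\ge e^{cR_\eps(t)|k|/(2\sqrt3)}$. Summing \eqref{key} over $k$ proves \eqref{radius}. If $\vph\in\mathscr P$, the term $k=0$ vanishes, and the last statement follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T4}]
\step{1}{Finite times}
Fix $T<T_*$ and let $\beta(t)=\frac\beta2(1-t/T)$. For $\mu\ge0$, set
$$[h]_\mu=\sum_k\sup_{t\le T}e^{-\mu t}\|\hat h(t,k)\|_{L^\infty(m_{\beta(t)})},\qquad \mathcal I(f,g)=\int_0^te^{-(t-s)v\cdot\nabla_x}Q(f,g)(s)\,ds .$$
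By Lemma~\ref{Lsplit}(1) and the conservation of energy, $\bar Q(1/m,1/m)\le C\nu/m$ for $m=m_{\beta(s)}$. Integrating in time, we get
$$[\mathcal I(f,g)]_\mu\le C\omega(\mu)\,[f]_0\,[g]_\mu,\qquad \omega(\mu)=\sup_v\frac{\nu(v)}{\mu+\beta\la v\ra^2/(2T)} .$$
Our assumption on $\beta$ ensures that $\omega(\mu)\to0$ as $\mu\to\infty$. In particular, solutions with $[\cdot]_0<\infty$ are unique.

A solution $F_a=F+h$ with datum $\tau_aF_0$ is a fixed point of
$$h=e^{-tv\cdot\nabla_x}(\tau_aF_0-F_0)+2\mathcal I(F,h)+\mathcal I(h,h).$$
By Cauchy's estimates, the first term is holomorphic in $a$, with norm $O(|a|)$. Choose $\mu$ such that $2C\omega(\mu)[F]_0\le1/2$, and use $[h]_0\le e^{\mu T}[h]_\mu$. For small complex $a$, the contraction principle gives a holomorphic family with $[F_a-F]_0\le C_T|a|$.

For real $a$, uniqueness shows that $F_a$ is the boost of $F$. Then \eqref{key} holds with $F$ and $F_a$ in place of $f$ and $g_a$, and it extends to complex $a$. This proves (1).

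\step{2}{Large times}
Here $\varsigma=1$. Choose $T$ such that $\|F(T)-M\|_{\bW(\bE_{q+2})}\le c_2/4$. For small $a$, Step 1 gives
$$|a|+\|F_a(T)-M_a\|_{\bW(\bE_{q+2})}<c_2 .$$
The total mass, momentum and energy of $F_a-M_a$ vanish at time $0$, hence at time $T$. Proposition~\ref{Pstab} continues $F_a$ to $[T,\infty)$. The continuation is holomorphic in $a$ and uniformly bounded in $\|\cdot\|_\infty$.

We check that, for $a=0$, this continuation is $F$. By the equation, each $\hat F(\cdot,k)$ is locally Lipschitz in time with values in $\bE_q$. By dominated convergence in $k$, it follows that $\|F-F(T')\|_\infty$, computed on $(T',T'+\theta)$, tends to $0$ with $\theta$. Suppose that the two solutions agree up to a time $T'\ge T$. Then $\|F(T')-M\|_{\bW(\bE_q)}\le c_1/2$, so $F$ is in the uniqueness class slightly beyond $T'$. Hence they agree for all times.

If $T$ was chosen with $\|F(T)-M\|_{\bW(\bE_{q+2})}$ small enough, the boosts of $F$ by small real $a$ also lie in the uniqueness class on $[T,\infty)$. Thus \eqref{key} holds for all $t\ge0$, on a fixed complex ball. This proves (2).
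\end{proof}

\subsection{The Landau--Coulomb equation}

\begin{proof}[Proof of Theorem~\ref{T5}]
We use the space $E_*$ and the facts (L1)--(L3) of the appendix. Let $Q$ be the symmetrized Landau operator.

\step{1}{The linear problem}
Consider $\partial_tf=\lin_\xi f+g$, with $f(0)\in E$ and $g\in L^2_tE_*'$. Multiplication by $e^{itv\cdot\xi}$ is bounded on $E_*$, locally uniformly in $t$. So $e^{itv\cdot\xi}f$ solves a parabolic problem with fixed form domain $E\cap E_*$. By Lions' theorem, there is a unique solution in $\mathcal C_tE\cap L^2_{\mathrm{loc}}E_*$, and it satisfies the energy identity.

The proof of Lemma~\ref{Lhypo} uses only this identity, the coercivity and boundedness of the form of $\lin$, and moments of $f$. It therefore applies with $E_*$ and $E_*'$ in place of $E_+$ and $E_-$. On the torus, $s=1$ for every mode.

\step{2}{Complex solutions}
Let
$$\|g\|_Z=\sum_k\big(\|\hat g(k)\|_{L^\infty_tE}+\|\hat g(k)\|_{L^2_tE_*}\big).$$
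By (L2) and $\|M_a-M\|_*\le C|a|$,
$$\sum_k\big\|\big(2Q(M_a-M,g)+Q(g,g)\big)^\wedge(k)\big\|_{L^2_tE_*'}\le C\big(|a|+\|g\|_Z\big)\|g\|_Z,$$
with the corresponding bound for differences. As in Proposition~\ref{Pstab}, for small $a\in\C^3$ we obtain a global solution $M_a+g_a$ with $g_a(0)=\tau_af_0$. It is holomorphic in $a$ and unique in a fixed small ball of $Z$.

\step{3}{Identification}
For real $|a|\le1$, we have $M_a/M\le Ce^{|v|}$. By (L3), the boost of $f=F-M$ therefore lies in that ball, if the datum is small enough. So it equals $g_a$, and \eqref{key} holds for real, hence for complex, $a$. We conclude as for Theorem~\ref{T3}.
\end{proof}

\appendix
\section{}

\subsection{Semigroup theory}

We use the following quantitative form of the Gearhart--Pr\"uss theorem \cite{HS}.

\begin{prop}\label{GP}
Let $\Lambda$ generate a $\mathcal C^0$-semigroup $S$ on a Hilbert space, with $\|S(t)\|\le C_1e^{\omega_1t}$. Suppose that its resolvent exists and is bounded by $C_2$ on $\Delta_\omega$. Then $\|S(t)\|\le Ce^{\omega t}$, where $C$ depends only on $C_1$, $C_2$, $\omega_1$ and $\omega$.
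\end{prop}

\subsection{The Landau operator}

The Landau--Coulomb operator is
$$Q_L(f,g)=\nabla_v\cdot\int\frac{|z|^2\,\mathrm{Id}-z\otimes z}{|z|^3}\,\big(f_*\nabla g-g\,(\nabla f)_*\big)\,dv_*,\qquad z=v-v_* .$$
It commutes with translations and rotations, conserves $\mathscr P$, and satisfies $Q_L(M_a,M_a)=0$. With $\tilde f=M^{-1/2}f$, the space $E_*$ is normed by
$$\|f\|_*=\|\la v\ra^{-1/2}\tilde f\|_{L^2}+\|\la v\ra^{-3/2}\nabla\tilde f\|_{L^2}+\|\la v\ra^{-3/2}v\wedge\nabla\tilde f\|_{L^2}.$$

\begin{itemize}
\item[(L1)] The linearized operator is symmetric, has kernel $\cN$, and satisfies $-\la\lin f,f\ra\ge c\|f^\perp\|_*^2$ \cite{Guo2}.
\item[(L2)] For some $\delta>0$, one has $|\la Q_L(f,g),h\ra|\le C\|M^\delta f\|\,\|g\|_*\|h\|_*$ \cite{Wang}. Note that $\|M^\delta f\|\le C\min(\|f\|,\|f\|_*)$.
\item[(L3)] Let $F_0=M+f_0\ge0$ be normalized, with $\|e^{\la v\ra}f_0\|_{\bW(E)}$ small. Then there is a unique global mild solution $F=M+f$, and $\|e^{\la v\ra}f\|_Z\le C\|e^{\la v\ra}f_0\|_{\bW(E)}$ \cite[Theorem 2.1]{DLSS}.
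\end{itemize}

\end{document}
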